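\documentclass[12pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Rh}{\widehat{\mathbb{R}}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}

\title{On the continuous part of the spectrum\\ of large random trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The eigenvalue distribution of a uniform random tree with $n$ vertices converges to a measure with a dense set of atoms. Bordenave, Sen and Vir\'ag left open whether this measure is purely atomic. We prove that it has a continuous part, whose support is the whole real line. A continuous part also exists for every critical Galton-Watson tree conditioned on its size whose reproduction law satisfies $\EE(\xi\log^+\xi)<\infty$, and we give a critical law for which there is none. For laws attracted to a stable distribution of index $\alpha\in(1,2]$, we deduce that the number of distinct eigenvalues is asymptotic to a positive multiple of $n$. Random recursive trees and linear preferential attachment trees are treated as well. The proofs regard resonant subtrees as rare mutations, and cut the spine of the tree conditioned to non-extinction at the first of them.
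\end{abstract}
\smallskip
\noindent\textbf{Keywords.} Random trees; Spectral measure; Skeleton tree; Neutral mutations; Q-processes; Anti-concentration.

\section{Introduction, models and main results}

Several classical families of random trees, among them uniform labelled, plane and binary trees, are critical Galton-Watson trees conditioned on their size. Their local structure was described by Grimmett (1980) and Aldous (1991), and their eigenvalues have been studied more recently. Bauer and Golinelli \cite{BG} found that about $13.4\%$ of the eigenvalues of a large uniform labelled tree are equal to zero, and Bhamidi, Evans and Sen \cite{BES} proved that the whole eigenvalue distribution converges, for this and many other models. General accounts of conditioned trees and of spectra of sparse graphs can be found in \cite{J12} and \cite{Bor}.

Let $\xi$ have law $(\pi_k:k\in\mathbb{Z}_+)$ and generating function $f$. We always assume that
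\begin{equation}\label{crit}
\EE(\xi)=1\qquad\text{and}\qquad \pi_1<1,
\end{equation}
so that $\pi_0>0$ and $\pi_k>0$ for some $k\geq2$. Let $T$ be a Galton-Watson tree with this reproduction law, and let $T_n$ be $T$ conditioned to have $n$ vertices, for those $n$ for which this is possible. When $\xi$ is Poisson, $T_n$ has the shape of a uniform labelled tree. For a finite rooted tree $t$, we write $|t|$ for its number of vertices and $t_v$ for the subtree formed by $v$ and its descendants. We write $A_t$ for the adjacency matrix of $t$, and $N_t(J)$ for the number of eigenvalues of $A_t$ in $J\subset\RR$, counted with multiplicity.

The limit of $T_n$ is a \emph{tree with a spine}. Such a tree consists of a line of ancestors $v_0,v_1,v_2,\ldots$, where $v_{j+1}$ is the mother of $v_j$, together with finite, possibly empty, forests $B_0,B_1,\ldots$ called bushes. The roots of $B_j$ are the children of $v_j$ that do not lie on the spine. We denote by $F_j$ the finite subtree rooted at $v_j$. Let $\widehat\xi$ have the size-biased law $\PP(\widehat\xi=k)=k\pi_k$. We define $\TT$ to be the tree with independent bushes in which $B_0$ is made of $\xi$ independent copies of $T$, and each $B_j$, $j\geq1$, is made of $\widehat\xi-1$ such copies. Read from $v_0$, and except for the law of the first bush, $\TT$ is the genealogy of the Galton-Watson process conditioned to non-extinction, the bushes being the families of the immigrants. In the Poisson case it is called the \emph{skeleton tree} \cite{Gri}.

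\begin{lemma}[Aldous \cite{Ald}, Janson \cite{J12}, Stufler \cite{Stu}]\label{Lfringe}
Under \eqref{crit}, the following holds as $n\to\infty$.
\begin{enumerate}
\item[i)] For every finite rooted tree $t$, the proportion of vertices $v$ of $T_n$ with $(T_n)_v=t$ converges in probability to $\PP(F_0=t)$.
\item[ii)] Seen from a uniformly chosen vertex, $T_n$ converges locally in distribution to $\TT$ seen from $v_0$.
\end{enumerate}
\end{lemma}

Let $\nu$ be the spectral measure at $v_0$ of the adjacency operator of $\TT$. The eigenvalue distribution $n^{-1}N_{T_n}$ converges to
$$\mu:=\EE(\nu),$$
see \cite{BES} and Lemma \ref{Lunif} below. We write $\mu_c$ for the continuous part of $\mu$, that is, what is left of $\mu$ when its atoms are removed.

The atoms are well understood. They come from finitely supported eigenvectors, a mechanism known from quantum percolation \cite{CCFST}. For the skeleton tree, it follows from Salez \cite{Sal15} that they sit exactly at the totally real algebraic integers, and a formula for the atoms of any unimodular tree is given in \cite{Sal20}. As for the continuous part, Bordenave, Sen and Vir\'ag \cite{BSV} proved that it is non-zero for every unimodular tree which has at least two ends with positive probability. This covers supercritical Poisson Galton-Watson trees, which for a large mean even have absolutely continuous spectrum \cite{AB}. The method of \cite{BSV} needs bi-infinite paths, and for trees with one end the conclusion can fail, as the canopy tree shows \cite{AW}. The skeleton tree has one end. It is singled out in \cite{BSV} as a natural example beyond their method, and to our knowledge the question whether its measure $\mu$ is purely atomic has remained open.

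Our first goal is to answer this question. For a finite rooted tree $t$, let $S(t)$ be the set of eigenvalues of $A_t$ that have an eigenvector not vanishing at the root. Put
$$q_\lambda:=\PP(\lambda\in S(T)),\qquad \Sigma:=\{\lambda\in\RR: q_\lambda>0\}.$$
The countable set $\Sigma$ is the set of atoms of $\mu$, see Corollary \ref{Catoms}.

\begin{theorem}\label{Tmain}
Suppose that \eqref{crit} holds and that $\EE(\xi\log^+\xi)<\infty$.
\begin{enumerate}
\item[i)] The measure $\mu$ is not purely atomic:
\begin{equation}\label{mass}
\mu_c(\RR)=1-\sum_{\lambda\in\Sigma}\big(f(1-q_\lambda)-1+q_\lambda\big)\in(0,1).
\end{equation}
The support of $\mu_c$ is the set of accumulation points of $\Sigma$. For the skeleton tree it is $\RR$.
\item[ii)] Almost surely, every bounded interval contains only finitely many $\lambda$ for which $\TT$ has a finitely supported $\lambda$-eigenvector that does not vanish at $v_0$.
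\end{enumerate}
\end{theorem}

The next result shows that some condition on the tail of $\xi$ is needed.

\begin{theorem}\label{Tatomic}
There is a reproduction law satisfying \eqref{crit} for which $\mu$ is purely atomic.
\end{theorem}

We then return to the finite trees. Let $N^{\rm d}_{t}(J)$ be the number of distinct eigenvalues of $A_t$ in $J$, and $N^{\rm s}_{t}(J)$ the number of simple ones. These numbers are not determined by the local limit, so they require a further argument.

\begin{theorem}\label{Tdistinct}
Suppose that \eqref{crit} holds and that $\xi$ is in the domain of attraction of a stable law of index $\alpha\in(1,2]$, which includes the case of finite variance. Then, in probability,
$$\sup_J\Big|\frac{N^{\rm d}_{T_n}(J)}{n}-\mu_c(J)\Big|+\sup_J\Big|\frac{N^{\rm s}_{T_n}(J)}{n}-\mu_c(J)\Big|\xrightarrow[n\to\infty]{}0,$$
where $J$ ranges over all intervals. In particular, the numbers of distinct and of simple eigenvalues of $T_n$ are both asymptotic to $\mu_c(\RR)\,n$, with $\mu_c(\RR)>0$.
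\end{theorem}

Our last result concerns two other models of \cite{BES}, whose limits also have one end. Fix $\beta\geq0$. Grow a tree from its root by attaching each new vertex to an existing one, chosen with probability proportional to $1+\beta k$, where $k$ is its number of children. The case $\beta=0$ is the random recursive tree, and $\beta>0$ gives linear preferential attachment.

\begin{theorem}\label{Tgrow}
For every $\beta\geq0$, the limiting eigenvalue distribution of these trees has a non-zero continuous part, whose support is $\RR$.
\end{theorem}

\begin{remark}
We do not decide whether $\mu_c$ is absolutely continuous, nor whether the random measure $\nu$ has a continuous part. We also do not claim that the moment condition in Theorem \ref{Tmain} is necessary.
\end{remark}

The approach has parallels in the work of Bertoin \cite{Ber} and of Blancas and Rivero \cite{BR} on rare neutral mutations. There, children are split into clones and mutants, the tree is cut at the mutations, and in \cite{BR} the population conditioned to non-extinction is described through independent immigrants. Here each real number $\lambda$ defines its own mutations: a vertex $v$ is a mutant if $\lambda\in S(t_v)$. Unlike those of \cite{Ber,BR}, these marks depend on the descendants of $v$. We cut the spine at the first bush that has a mutant root. An atom of $\mu$ can be seen from $v_0$ only if the spine vertex just below the cut is a mutant too. The independent immigrants below the cut make this exponentially unlikely in the height of the cut, uniformly for bounded $\lambda$. Hence $v_0$ sees too few atoms of $\mu$ to account for its spectral measure.

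Section \ref{Sprel} collects facts on finite trees and computes the atoms of $\mu$. Section \ref{Sspine} deals with the infinite tree and contains the proofs of Theorems \ref{Tmain} and \ref{Tatomic}. Theorems \ref{Tdistinct} and \ref{Tgrow} are proved in Section \ref{Sasym}. Two anti-concentration estimates are established in the appendices.

\section{Preliminaries}\label{Sprel}

For a finite tree $t$ with root $r$, let
$$G_t(z):=\langle\delta_r,(z-A_t)^{-1}\delta_r\rangle .$$
This rational function has simple poles with positive residues, and its set of poles is $S(t)$. For a finite forest $b$, put $V_b:=\sum_{t\in b}G_t$ and $S(b):=\bigcup_{t\in b}S(t)$. Positive residues cannot cancel, so the set of poles of $V_b$ is $S(b)$. Note that $|S(b)|\leq|b|$, where $|b|$ is the number of vertices of $b$.

If $b$ is the forest obtained by deleting the root of $t$, then Cramer's rule and the Schur complement formula give
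\begin{equation}\label{schur}
G_t(z)=\frac{\det(z-A_b)}{\det(z-A_t)}=\frac1{z-V_b(z)} .
\end{equation}
We evaluate these functions at real points, with values in $\Rh:=\RR\cup\{\infty\}$. The conventions are that $1/0=\infty$, that $1/\infty=0$, and that a sum is $\infty$ as soon as one of its terms is.

The function $z-V_b(z)$ increases from $-\infty$ to $+\infty$ on each component of $\RR\setminus S(b)$. Therefore the zeros of $G_t$ are simple, they form the set $S(b)$, and they alternate with the poles. In particular $|S(t)|=1+|S(b)|$, so $|S(t)|$ exceeds the height of $t$. By \eqref{schur}, for every interval $J$, possibly reduced to a point,
\begin{equation}\label{toll}
\Delta_J(t):=N_t(J)-N_b(J)=|S(t)\cap J|-|S(b)\cap J|\in\{-1,0,1\}.
\end{equation}
Summing over the vertices, we get
\begin{equation}\label{additive}
N_t(J)=\sum_{v\in t}\Delta_J(t_v).
\end{equation}
It follows that every eigenvalue of $A_t$ belongs to $S(t_v)$ for some $v$.

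The adjacency operator of a tree with a spine is essentially self-adjoint on the finitely supported functions. Indeed, the edges of the spine contribute a bounded operator, and the remaining edges contribute a direct sum of finite symmetric matrices. We denote its closure by $A$. Thus $\nu$, the spectral measure of $A$ for the vector $\delta_{v_0}$, is well defined. The next lemma is a standard consequence of local convergence (compare \cite{BES,BL,Bor}), and we prove it in the form that we need.

\begin{lemma}\label{Lunif}
Let $T_n$ be any random rooted trees with $n$ vertices which satisfy i) and ii) of Lemma \ref{Lfringe} for some random tree with a spine, and let $\mu=\EE(\nu)$. Then $\mu(J)=\EE(\Delta_J(F_0))$ for every interval $J$, and $\sup_J|n^{-1}N_{T_n}(J)-\mu(J)|\to0$ in probability.
\end{lemma}

\begin{proof}
Let $p_n(t)$ be the proportion in i). By \eqref{toll} and \eqref{additive},
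$$\sup_J\big|n^{-1}N_{T_n}(J)-\EE(\Delta_J(F_0))\big|\leq\sum_t|p_n(t)-\PP(F_0=t)|.$$
By Scheff\'e's lemma the right side tends to $0$ in probability, and so also in mean. Hence the probability measures $\bar\mu_n:=n^{-1}\EE(N_{T_n})$ converge, uniformly over intervals, to a probability measure that gives mass $\EE(\Delta_J(F_0))$ to $J$.

To identify the limit, note that $\bar\mu_n$ is the mean spectral measure of $T_n$ at a uniform vertex. By ii) and Skorokhod's theorem, we can realize all the trees on one vertex set, with the uniform vertex at $v_0$, in such a way that almost surely $A_{T_n}\varphi=A\varphi$ for large $n$ whenever $\varphi$ is finitely supported. These functions form a core for $A$, so the resolvents converge strongly \cite[Theorem VIII.25]{RS}. The spectral measures at $v_0$ then converge weakly, and $\bar\mu_n\to\mu$ weakly.
\end{proof}

Given $\lambda\in\RR$, we call a vertex $v$ of a tree $t$ a \emph{$\lambda$-mutant} if $\lambda\in S(t_v)$, and a \emph{$\lambda$-clone} otherwise. By \eqref{schur}, $G_t(\lambda)=0$ if and only if the root has a mutant child. In this sense a mutation erases all the information carried by the rest of the family. In the tree $T$, the children of the root are mutants independently with probability $q_\lambda$. So the numbers $\xi^{(c)}$ and $\xi^{(m)}$ of clone and mutant children have the binomial law used in \cite{Ber,BR},
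$$\PP(\xi^{(c)}=k,\ \xi^{(m)}=l)=\pi_{k+l}\binom{k+l}{k}(1-q_\lambda)^kq_\lambda^l .$$
This yields a simple expression for the atoms, to be compared with the general formula of \cite{Sal20}.

\begin{corollary}\label{Catoms}
Under \eqref{crit}, for every $\lambda\in\RR$,
$$\mu(\{\lambda\})=\EE\big((\xi^{(m)}-1)^+\big)=f(1-q_\lambda)-1+q_\lambda .$$
The set of atoms of $\mu$ is $\Sigma$, and the support of $\mu$ is the closure of $\Sigma$.
\end{corollary}

\begin{proof}
The tree $F_0$ has the law of $T$. Lemma \ref{Lunif} and \eqref{toll} give $\mu(\{\lambda\})=q_\lambda-\PP(\xi^{(m)}\geq1)$, and $q_\lambda=\EE(\xi^{(m)})$ by criticality. This proves the formula. Since $\PP(\xi\geq2)>0$, its value is positive exactly when $q_\lambda>0$. Finally, all the eigenvalues of $T_n$ lie in $\Sigma$ by \eqref{additive}, so $\mu$ is carried by the closure of $\Sigma$.
\end{proof}

We shall also need moments of the size of a bush.

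\begin{lemma}\label{Lbush}
Assume \eqref{crit}. If $\EE(\xi\log^+\xi)<\infty$, then $\EE(\log(1+|B_1|))<\infty$. If $\EE(\xi^{1+\varepsilon})<\infty$ for some $\varepsilon>0$, then $\EE(|B_1|^\eta)<\infty$ for some $\eta\in(0,1)$.
\end{lemma}

\begin{proof}
For $z\in(0,1)$, the number $y=\EE(z^{|T|})$ solves $y=zf(y)$. The quantity $f(y)-y$ is the mean of $(Z-1)^+$, where $Z$ is binomial with parameters $\xi$ and $1-y$. Therefore
$$\PP(\xi\geq2)(1-y)^2\leq f(y)-y=(1-z)f(y)\leq1-z .$$
Taking $z=1-1/k$ gives $\PP(|T|\geq k)=O(k^{-1/2})$, so $C:=\EE(|T|^{1/3})$ is finite. By subadditivity, $\EE(|B_1|^{1/3}\mid\widehat\xi\,)\leq C\widehat\xi$. Jensen's inequality now gives, for $\eta\leq1/3$,
$$\EE\big(\log(1+|B_1|)\mid\widehat\xi\,\big)\leq3\log(1+C\widehat\xi\,),\qquad \EE\big(|B_1|^\eta\mid\widehat\xi\,\big)\leq(C\widehat\xi\,)^{3\eta}.$$
Both claims follow from the definition of $\widehat\xi$.
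\end{proof}

\section{The tree conditioned to non-extinction}\label{Sspine}

In this section we study the spectral measure $\nu$ of a tree with a spine. The first two subsections do not use the particular law of $\TT$.

\subsection{Cutting at the first mutation}

Write $V_j:=V_{B_j}$ and $x_j:=G_{F_j}$. Thus $V_j(\lambda)=\infty$ means that some root of $B_j$ is a $\lambda$-mutant, and $x_j(\lambda)=\infty$ means that $v_j$ is one. By \eqref{schur},
\begin{equation}\label{chain}
x_j(\lambda)=\frac1{\lambda-V_j(\lambda)-x_{j-1}(\lambda)},\qquad j\geq0,
\end{equation}
with $x_{-1}=0$. For $n\geq0$ we define the set of \emph{coincidences} at level $n$ by
$$\CC_n:=\big\{\lambda\in\RR:\ V_0(\lambda),\ldots,V_n(\lambda)\text{ are finite and }x_n(\lambda)=V_{n+1}(\lambda)=\infty\big\},$$
and we put $\CC:=\bigcup_n\CC_n$. Each $\CC_n$ is a subset of the finite set $S(B_{n+1})$.

These definitions also apply to a finite rooted tree with a distinguished vertex $v_0$. The spine is then the path $v_0,\ldots,v_m$ from $v_0$ to the root, and $\CC_n$ is defined for $n<m$. The following lemma is close in spirit to Parter's description of multiple eigenvalues of trees \cite{Par}.

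\begin{lemma}\label{Lcoin}
Let $\varphi$ be a function on the vertices such that $\sum_{w\sim v}\varphi(w)=\lambda\varphi(v)$ for every $v$, and $\varphi(v_0)\neq0$. Then $\lambda\in\CC$ in each of the following cases:
\begin{enumerate}
\item[a)] $V_j(\lambda)=\infty$ for some $j$;
\item[b)] the spine is infinite and $\varphi$ is finitely supported;
\item[c)] the tree is finite and $\varphi$ vanishes at the root.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t$ be one of the trees of $B_j$, with root $r$. The restriction of $\varphi$ to $t$ satisfies
$$(\lambda-A_t)\varphi|_t=\varphi(v_j)\delta_r .$$
If $\lambda\in S(t)$, take the scalar product with a $\lambda$-eigenvector of $A_t$ that does not vanish at $r$; this gives $\varphi(v_j)=0$. If $\lambda\notin S(t)$, then $\delta_r$ is orthogonal to the kernel of $\lambda-A_t$, and so $\varphi(r)=G_t(\lambda)\varphi(v_j)$. Hence $\varphi(v_j)=0$ when $V_j(\lambda)=\infty$, whereas
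\begin{equation}\label{three}
\varphi(v_{j+1})+\varphi(v_{j-1})=(\lambda-V_j(\lambda))\varphi(v_j)\qquad\text{when }V_j(\lambda)\neq\infty .
\end{equation}
Here $\varphi(v_{-1}):=0$, and $\varphi(v_{m+1}):=0$ if the spine ends at $v_m$.

In cases b) and c), two consecutive values $\varphi(v_j)$, $\varphi(v_{j+1})$ vanish for some $j\geq0$. If all the $V_i(\lambda)$ were finite, then \eqref{three}, read downwards, would give $\varphi(v_0)=0$. So these cases reduce to a).

In case a), let $n+1$ be the first index at which $V_{n+1}(\lambda)=\infty$. Then $\varphi(v_{n+1})=0$, so $n\geq0$. Moreover $\varphi(v_n)\neq0$, since otherwise \eqref{three} would again give $\varphi(v_0)=0$. The restriction of $\varphi$ to $F_n$ is thus an eigenvector of $A_{F_n}$ that does not vanish at $v_n$. This means that $x_n(\lambda)=\infty$, and $\lambda\in\CC_n$.
\end{proof}

The second lemma shows that the first bush alone can force $\nu$ to charge an interval.

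\begin{lemma}\label{Ltwo}
If $\lambda_1<\lambda_2$ both belong to $S(B_0)$, then $\nu((\lambda_1,\lambda_2))>0$.
\end{lemma}

\begin{proof}
For $i=1,2$, choose a tree of $B_0$ and a real $\lambda_i$-eigenvector $\chi_i$ of that tree which equals $1$ at its root. Extend $\chi_i$ by zero. Then
\begin{equation}\label{chi}
(A-\lambda_i)\chi_i=\delta_{v_0}\qquad\text{and}\qquad\chi_i(v_0)=0 .
\end{equation}
By the symmetry of $A$, we have $(\lambda_2-\lambda_1)\langle\chi_1,\chi_2\rangle=\chi_2(v_0)-\chi_1(v_0)=0$.

Let $E$ be the spectral resolution of $A$, and let $\rho:=\langle\chi_1,E(\cdot)\chi_2\rangle$. This is a finite signed measure of total mass $0$. By \eqref{chi},
$$\nu(dx)=(x-\lambda_1)(x-\lambda_2)\,\rho(dx).$$
In particular $E(\{\lambda_i\})\delta_{v_0}=0$. Using \eqref{chi} again, we get $E(\{\lambda_1\})\chi_2=E(\{\lambda_2\})\chi_1=0$, so $\rho$ has no atom at $\lambda_1$ or $\lambda_2$. Therefore
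$$\int_{\RR\setminus\{\lambda_1,\lambda_2\}}\frac{\nu(dx)}{(x-\lambda_1)(x-\lambda_2)}=\rho(\RR)=0 .$$
The domain of integration has $\nu$-measure $1$, and the integrand is positive outside $[\lambda_1,\lambda_2]$. Hence $\nu((\lambda_1,\lambda_2))>0$.
\end{proof}

\subsection{Independent immigrants}

Suppose now that the bushes are independent, though not necessarily identically distributed. For $x\in\Rh$, let $x_n^x(\lambda)$ be obtained from \eqref{chain} for $j=1,\ldots,n$, starting from the value $x$ at level $0$. For $R>0$, define
$$\theta_n(R):=\sup_{|\lambda|\leq R}\ \sup_{x\in\Rh}\ \PP\big(V_1(\lambda),\ldots,V_n(\lambda)\text{ are finite and }x_n^x(\lambda)=\infty\big).$$
In particular $\theta_0(R)=1$.

\begin{proposition}\label{Pcrit}
Let the bushes be independent, and let $\Sigma\subset\RR$ be a countable set. Assume that
\begin{enumerate}
\item[H1)] for every $\lambda\in\Sigma$, almost surely $\lambda\in S(B_j)$ for some $j$;
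\item[H2)] $\PP(\{\lambda_1,\lambda_2\}\subset S(B_0))>0$ for all $\lambda_1,\lambda_2\in\Sigma$;
\item[H3)] $\sum_{n\geq0}\EE\big(1\wedge\theta_n(R)|B_{n+1}|\big)<\infty$ for every $R>0$.
\end{enumerate}
Then almost surely $\CC$ has finitely many points in each bounded interval. Moreover, $\PP(\nu(O\setminus\Sigma)>0)>0$ for every open set $O$ that contains an accumulation point of $\Sigma$.
\end{proposition}

\begin{proof}
Let $J\subset[-R,R]$ be an interval, and condition on $B_0$ and $B_{n+1}$. This fixes the function $x_0$ and the finite set $S(B_{n+1})\cap J$, and it does not change the law of $B_1,\ldots,B_n$. Each point of that finite set belongs to $\CC_n$ with conditional probability at most $\theta_n(R)$. Hence
\begin{equation}\label{key}
\PP(\CC_n\cap J\neq\varnothing\mid B_0)\leq e_n(J):=\EE\big(1\wedge\theta_n(R)\,|S(B_{n+1})\cap J|\big).
\end{equation}
Since $|S(B_{n+1})|\leq|B_{n+1}|$, the first assertion follows from H3) and the Borel-Cantelli lemma.

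Let $\lambda_0\in O$ be an accumulation point of $\Sigma$. We may suppose that $\Sigma$ accumulates at $\lambda_0$ from the right, the other case being symmetric. Take $R=|\lambda_0|+1$ and $J_\varepsilon=(\lambda_0,\lambda_0+\varepsilon)$ with $\varepsilon<1$. As $\varepsilon\downarrow0$ the intervals $J_\varepsilon$ decrease to the empty set, so each finite set $S(B_{n+1})$ eventually misses them. By H3) and dominated convergence, $\sum_ne_n(J_\varepsilon)\to0$. Fix $J=J_\varepsilon\subset O$ for which this sum is at most $1/2$.

Now choose $\lambda_1<\lambda_2$ in $\Sigma\cap J$. By H2) and \eqref{key}, the event
$$\{\lambda_1,\lambda_2\}\subset S(B_0)\quad\text{and}\quad\CC\cap J=\varnothing$$
has positive probability. On this event $\nu(J)>0$, by Lemma \ref{Ltwo}. On the other hand, if $\nu(\{\lambda\})>0$, then $A$ has a $\lambda$-eigenvector that does not vanish at $v_0$. So by H1) and Lemma \ref{Lcoin} a), almost surely every atom of $\nu$ in $\Sigma$ belongs to $\CC$. On our event we thus have $\nu(J\cap\Sigma)=0$ almost surely, and therefore $\nu(J\setminus\Sigma)>0$.
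\end{proof}

To check H3) we use the next lemma, which is proved in Appendix \ref{Aanti}. Put
$$Q_j(R):=\sup_{|\lambda|\leq R}\ \sup_{y\in\RR}\ \PP\big(V_j(\lambda)\in[y,y+2]\big).$$

\begin{lemma}\label{Lanti}
Let the bushes be independent and let $R>0$.
\begin{enumerate}
\item[i)] Suppose that $B_1,B_2,\ldots$ have the same law, and that there are $p,\delta>0$ with the following property. For each $|\lambda|\leq R$, either $\PP(V_1(\lambda)=\infty)\geq p$, or $V_1(\lambda)$ takes two real values at distance at least $\delta$, each with probability at least $p$. Then $\theta_n(R)\leq\gamma^{\lfloor n/2\rfloor}$ for some $\gamma=\gamma(p,\delta)<1$.
\item[ii)] In general,
$$\theta_n(R)\leq\prod_{j=1}^{\lfloor n/2\rfloor}\Big(\sqrt{Q_{2j-1}(R)}+\sqrt{Q_{2j}(R)}\Big).$$
\end{enumerate}
\end{lemma}

\subsection{Proof of Theorem \ref{Tmain}}

We verify the hypotheses of Proposition \ref{Pcrit} for the tree $\TT$ and the set $\Sigma=\{\lambda:q_\lambda>0\}$. Fix $k\geq2$ with $\pi_k>0$. For $\lambda\in\Sigma$, the events $\{\lambda\in S(B_j)\}$, $j\geq1$, are independent and have probability at least $k\pi_kq_\lambda>0$. This gives H1). The probability in H2) is at least $\pi_kq_{\lambda_1}q_{\lambda_2}>0$.

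Let $b$ be the forest made of $k-1$ single vertices. Let $b'$ be obtained from $b$ by giving $k$ children, all of them leaves, to one of these vertices. There is $p>0$ such that $B_1$ equals each of $b$ and $b'$ with probability at least $p$. We have
$$V_b(z)=\frac{k-1}z,\qquad V_{b'}(z)=\frac{k-2}z+\frac z{z^2-k}.$$
If $\lambda\in\{0,\pm\sqrt k\}$, then one of these functions is infinite at $\lambda$. For all other $\lambda\in[-R,R]$ both are finite, and
$$|V_{b'}(\lambda)-V_b(\lambda)|=\frac k{|\lambda|\,|\lambda^2-k|}\geq\frac k{R(R^2+k)} .$$
By Lemma \ref{Lanti} i), there is $\gamma_R\in(0,1)$ such that
\begin{equation}\label{expo}
\theta_n(R)\leq\gamma_R^{\lfloor n/2\rfloor},\qquad n\geq0 .
\end{equation}
For $x\geq0$ we have $\sum_n\big(1\wedge\gamma_R^{\lfloor n/2\rfloor}x\big)\leq C_R(1+\log(1+x))$. So H3) follows from Lemma \ref{Lbush}.

Part ii) of the theorem now follows from Proposition \ref{Pcrit} and Lemma \ref{Lcoin} b).

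We turn to part i). By Corollary \ref{Catoms}, $\mu_c(O)=\EE(\nu(O\setminus\Sigma))$ for every open set $O$. So by Proposition \ref{Pcrit}, each accumulation point of $\Sigma$ is in the support of $\mu_c$. Any other point has a neighbourhood that contains at most one point of the support of $\mu$, and is therefore not in the support of $\mu_c$.

The set $\Sigma$ does have an accumulation point. Indeed, let $t$ be a finite tree in which every vertex has $0$ or $k$ children. Then $S(t)\subset\Sigma\cap[-k-1,k+1]$, and $|S(t)|$ exceeds the height of $t$, which can be arbitrarily large. Hence $\mu_c(\RR)>0$. The identity in \eqref{mass} is Corollary \ref{Catoms}, and $\mu_c(\RR)<1$ because $q_0\geq\pi_0>0$.

Finally, in the Poisson case every finite tree has positive probability. By \eqref{additive}, $\Sigma$ is then the set of all eigenvalues of finite trees. By \cite{Sal15} this is the set of totally real algebraic integers, which contains $\mathbb{Z}+\sqrt2\,\mathbb{Z}$ and is dense in $\RR$. \qed

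\subsection{Interpretation and proof of Theorem \ref{Tatomic}}

A coincidence at level $n$ occurs when an immigrant family at level $n+1$ reproduces an eigenvalue of the whole tree $F_n$. Under the moment condition, the bushes are too small to do this infinitely often in a bounded interval. If the tail of $\widehat\xi$ is heavy enough, a bush may instead contain many exact copies of $F_n$, and the spectrum is then atomic for reasons of symmetry, as in the canopy tree.

\begin{proof}[Proof of Theorem \ref{Tatomic}]
Regard $F_n$ as a plane tree, in which each spine vertex is placed uniformly at random among its siblings. A spine vertex $v_j$, $j\geq1$, has $k$ children with $v_{j-1}$ at a prescribed place with probability $k\pi_k/k=\pi_k$. Hence, for every law satisfying \eqref{crit}, every finite plane tree $t$ and every vertex $u$ of $t$ at height $n$,
\begin{equation}\label{pointed}
\PP\big((F_n,v_0)=(t,u)\big)=\PP(T=t).
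\end{equation}

We shall choose integers $2=k_1<k_2<\cdots$, set $\pi_{k_i}=2^{-i}/k_i$, and put the remaining mass at $0$. Any such law satisfies \eqref{crit}, and $r_i:=\PP(\widehat\xi\geq k_i)=2^{1-i}$.

Suppose that $k_1,\ldots,k_{i-1}$ have been chosen, where $i\geq2$. Let $T'$ be the Galton-Watson tree whose reproduction law $\pi'$ agrees with $\pi$ at $k_1,\ldots,k_{i-1}$ and has its remaining mass at $0$. This law has mean $1-r_i$, so $r_i\EE(|T'|)=1$. Choose a finite set $\mathcal F$ of possible values of $T'$ such that
$$r_i\sum_{t\in\mathcal F}|t|\,\PP(T'=t)>1-1/i .$$
Let $L$ be the first $n\geq0$ such that $v_{n+1}$ has at least $k_i$ children. By \eqref{pointed},
$$\PP(F_L=t)=r_i|t|\,\PP(T=t),\qquad t\in\mathcal F.$$
Since $0\leq\pi'_0-\pi_0\leq1/k_i$, we have $\PP(T=t)\to\PP(T'=t)>0$ as $k_i\to\infty$ for each $t\in\mathcal F$, uniformly in the choice of $k_{i+1},k_{i+2},\ldots$ Given $F_L$, the bush $B_{L+1}$ contains at least $k_i-1$ independent copies of $T$. We can therefore fix $k_i$ so large that, whatever the later choices, $B_{L+1}$ contains at least $i$ copies of $F_L$ with probability at least $1-2/i$.

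On this event, $i+1$ copies of $F_L$, one of which contains $v_0$, are attached to $v_{L+1}$. Consider the functions that are supported on these copies and sum to zero over each set of $i+1$ corresponding vertices. They form a finite-dimensional space which is invariant under $A$. The eigenvalues of $A$ on this space are eigenvalues of $F_L$, so they lie in $\Sigma$. The projection of $\delta_{v_0}$ on this space has squared norm $i/(i+1)$. Consequently
$$\mu(\Sigma)\geq\Big(1-\frac2i\Big)\frac i{i+1}\qquad\text{for every }i\geq2,$$
and $\mu(\Sigma)=1$.
\end{proof}

\section{Asymptotic behavior}\label{Sasym}

\subsection{The $\alpha$-stable case}

In this subsection we work under the hypotheses of Theorem \ref{Tdistinct}, and we transfer the bound on coincidences from $\TT$ to $T_n$. Let $\PP_n$ be the law of $T_n$ together with a uniformly chosen vertex $v_0$. As before, $\PP$ refers to $\TT$.

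\begin{lemma}\label{Ltransfer}
For all $R,\varepsilon>0$ there is a finite set $\Lambda\subset\Sigma$ such that
$$\limsup_{n\to\infty}\PP_n\big(\CC\cap[-R,R]\not\subset\Lambda\big)\leq\varepsilon .$$
\end{lemma}

\begin{proof}
Let $\Xi_n$ be a sum of $n$ independent copies of $\xi$, with $\Xi_0=0$. By the cycle lemma (see \cite{J16}), for a plane tree $t$ with $k\leq n$ vertices, the expected number of $v$ with $(T_n)_v=t$ is $n\,w_n(k)\,\PP(T=t)$, where
$$w_n(k):=\frac{\PP(\Xi_{n-k}=n-k)}{\PP(\Xi_n=n-1)} .$$
Together with \eqref{pointed}, this gives, for every vertex $u$ of $t$ at height $j$,
\begin{equation}\label{density}
\PP_n\big((F_j,v_0)=(t,u)\big)=w_n(k)\,\PP\big((F_j,v_0)=(t,u)\big).
\end{equation}

Let $d$ be the greatest common divisor of the support of $\xi$. All possible sizes $n$ and $k$ are congruent to $1$ modulo $d$. Gnedenko's local limit theorem \cite[Theorem 4.2.1]{IL} states that
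$$b_n\PP(\Xi_n=x)=d\,g\big((x-n)/b_n\big)+o(1)\qquad\text{uniformly in }x\in d\mathbb{Z}.$$
Here $b_n$ is regularly varying with index $1/\alpha$, and $g$ is a continuous stable density with $g(0)>0$. It follows that $\sup_kw_n(k)=O(n)$, and that $w_n(k)\to1$ uniformly over the possible sizes $k\leq\sqrt n$.

Since $\alpha>1$, Lemma \ref{Lbush} gives $\eta\in(0,1)$ with $\EE(|B_1|^\eta)<\infty$, and its proof allows us to assume that $\EE(|T|^\eta)<\infty$. Put $m=\lceil\log^2n\rceil$. Then $\EE(|F_m|^\eta)=O(m)$, so $\PP(|F_m|>\sqrt n)\to0$. By \eqref{density}, the ancestor $v_m$ exists with $\PP_n$-probability tending to one, and the total variation distance between the laws of $(F_m,v_0)$ under $\PP_n$ and $\PP$ tends to zero. This pair determines $\CC_0,\ldots,\CC_{m-1}$.

For the higher levels we use \eqref{density} for $(F_{j+1},v_0)$, which determines $\CC_j$. By \eqref{key}, \eqref{expo} and the inequality $1\wedge x\leq x^\eta$,
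$$\sum_{j\geq m}\PP_n(\CC_j\cap[-R,R]\neq\varnothing)\leq O(n)\,\EE(|B_1|^\eta)\sum_{j\geq m}\gamma_R^{\eta\lfloor j/2\rfloor}\xrightarrow[n\to\infty]{}0 .$$
So the upper limit in the statement is at most $\PP(\CC\cap[-R,R]\not\subset\Lambda)$. Under $\PP$, the set $\CC\cap[-R,R]$ is almost surely a finite subset of the countable set $\Sigma$. Hence this probability is at most $\varepsilon$ when $\Lambda$ is large enough.
\end{proof}

\subsection{Proof of Theorem \ref{Tdistinct}}

Fix $\varepsilon>0$, and choose $R$ such that $\mu([-R,R])\geq1-\varepsilon$. Take $\Lambda$ as in Lemma \ref{Ltransfer}, and enlarge it so that $\mu(\Sigma\setminus\Lambda)\leq\varepsilon$.

Let $H_n$ be the span of the eigenvectors of $A_{T_n}$ that vanish at the root and have their eigenvalue in $[-R,R]\setminus\Lambda$. Its dimension is at most the number of vertices at which one of these eigenvectors is non-zero. If $v_0$ is such a vertex, then $\CC\cap[-R,R]\not\subset\Lambda$ by Lemma \ref{Lcoin} c). Therefore
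\begin{equation}\label{dim}
\limsup_{n\to\infty}n^{-1}\EE(\dim H_n)\leq\varepsilon .
\end{equation}

An eigenvalue in $[-R,R]\setminus\Lambda$ of multiplicity $l\geq2$ contributes at least $l-1\geq l/2$ to $\dim H_n$. So for every interval $J$,
$$N_{T_n}\big((J\cap[-R,R])\setminus\Lambda\big)-2\dim H_n\leq N^{\rm s}_{T_n}(J)\leq N^{\rm d}_{T_n}(J)\leq N_{T_n}(J\setminus\Lambda)+|\Lambda| .$$
The sets on the far left and far right are unions of at most $|\Lambda|+1$ intervals, and their $\mu$-measures differ from $\mu_c(J)$ by at most $\varepsilon$. By Lemma \ref{Lunif} and \eqref{dim}, the expectation of each supremum in the theorem has upper limit at most $3\varepsilon$. As $\varepsilon$ is arbitrary, the convergence follows. The constant $\mu_c(\RR)$ is positive by Theorem \ref{Tmain}. \qed

\subsection{The recursive and preferential attachment case}\label{Sgrow}

Let $Y(s)$ be the family tree at time $s$ of a population that starts with one individual, and in which an individual with $k$ children gives birth at rate $1+\beta k$. The trees of Theorem \ref{Tgrow} are the successive values of $Y$. The total birth rate is at most $(1+\beta)|Y(s)|$, so
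\begin{equation}\label{meanY}
\EE(|Y(s)|)\leq e^{(1+\beta)s}.
\end{equation}
The ages at which one individual gives birth form a mixed Poisson process with intensity $We^{\beta s}ds$. Here $W=1$ if $\beta=0$, and otherwise $W$ has the gamma law with shape $1/\beta$ and mean $1$. The Malthusian parameter is $1+\beta$.

These trees satisfy i) and ii) of Lemma \ref{Lfringe}, and the limit is the stable pedigree of Nerman and Jagers \cite{NJ}; see \cite{Ald,RTV} and \cite[Section 5]{HJ}. In this tree with a spine, the age of $v_0$ is exponential with rate $1+\beta$. The lives of $v_1,v_2,\ldots$ are independent, and their law is obtained from that of an ordinary life by distinguishing one birth, a birth at age $s$ having weight $e^{-(1+\beta)s}$. The distinguished child is the preceding spine vertex, and all other individuals have ordinary independent lives.

By the Mecke formula for Poisson processes, this amounts to the following construction. Let $s_0$ be exponential with rate $1+\beta$, and let the increments $s_j-s_{j-1}$ be exponential with rate $1$. Let $W_0$ have the law of $W$, and let $W_1,W_2,\ldots$ have its size-biased law. All these variables are independent, and we call their collection the \emph{environment}. Given the environment, the bushes are independent. The bush $B_j$ consists of independent copies of $Y(s)$, one for each point $s$ of a Poisson process with intensity
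\begin{equation}\label{intensity}
W_j\,e^{\beta(s_j-s)}\,ds,\qquad 0<s<s_j .
\end{equation}
Almost surely,
\begin{equation}\label{env}
s_j/j\to1\qquad\text{and}\qquad(\log W_j)/j\to0 .
\end{equation}
We fix an environment that satisfies \eqref{env}, and compute $Q_j(R)$ and $\theta_n(R)$ under the conditional law. The following estimate is proved in Appendix \ref{Aconc}.

\begin{lemma}\label{Lconc}
For every $R>0$, we have $Q_j(R)\to0$ as $j\to\infty$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{Tgrow}]
Let $\Sigma$ be the set of all eigenvalues of finite trees, which is countable and dense in $\RR$. By Lemma \ref{Lunif}, the limiting eigenvalue distribution is $\mu=\EE(\nu)$, and it has no atom outside $\Sigma$. We apply Proposition \ref{Pcrit} conditionally on the environment.

By \eqref{additive}, each $\lambda\in\Sigma$ belongs to $S(t)$ for some finite rooted tree $t$, and $Y(s)$ has the shape of $t$ with positive probability for every $s>0$. This gives H2). By \eqref{intensity} and \eqref{env}, the number of copies of $t$ in $B_j$ is Poisson with a mean that stays away from $0$ as $j\to\infty$. This gives H1).

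By \eqref{meanY} and \eqref{intensity}, the conditional mean of $|B_j|$ is at most $W_je^{(1+\beta)s_j}$, which is $e^{O(j)}$. By Lemma \ref{Lconc} and Lemma \ref{Lanti} ii), $\theta_n(R)$ decays faster than any exponential. This gives H3).

Thus, for every non-empty open set $O$ and almost every environment, $\nu(O\setminus\Sigma)>0$ with positive conditional probability. It follows that $\mu_c(O)=\EE(\nu(O\setminus\Sigma))>0$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{Lanti}}\label{Aanti}

We show that two steps of the recursion \eqref{chain} contract an $\ell^2$ norm. Contractions of this kind are a known tool for products of random matrices; in particular, Shubin, Vakilian and Wolff \cite{SVW} proved a two-step bound on $L^2$ for the Anderson-Bernoulli model. We work with the counting measure, because we need to bound atoms.

Fix $\lambda\in[-R,R]$, and let $\ell^2(\Rh)$ be the space of square-summable functions on $\Rh$. For $y\in\RR$, let $(\tau_yg)(x)=g(x-y)$, where $\infty-y=\infty$. The map $\iota(x)=1/(\lambda-x)$ is a bijection of $\Rh$, and we put $Ug=g\circ\iota^{-1}$. The operators $\tau_y$ and $U$ are unitary. Since $V_j(\lambda)$ takes countably many values, we may define
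$$P_j:=\sum_{y\in\RR}\PP(V_j(\lambda)=y)\,\tau_y,$$
and $\|P_j\|\leq1$. The recursion \eqref{chain} reads $x_j=\iota(x_{j-1}+V_j)$. So the probability in the definition of $\theta_n(R)$ equals
$$\big(UP_n\cdots UP_1\one_{\{x\}}\big)(\infty)\leq\prod_{j=1}^{\lfloor n/2\rfloor}\|P_{2j}UP_{2j-1}\| .$$
It is enough to bound one factor, say $\|P_2UP_1\|$. Put $I=[\lambda-1,\lambda+1]$ and $I'=[-1,1]$. Both parts of the proof rest on the inclusion
\begin{equation}\label{ping}
\iota(\Rh\setminus I)\subset I' .
\end{equation}

\begin{proof}[Proof of i)]
If $\PP(V_1(\lambda)=\infty)\geq p$, then $\|P_1\|\leq1-p$ and we are done. Otherwise, let $y,y'$ be the two values in the hypothesis, and put $\tau=\tau_{y'-y}$ and $M=(1+\tau)/2$. Then $P_1=P_2=2p\,\tau_yM+P'$, with $\|P'\|\leq1-2p$. Since $\tau_y$ commutes with $M$,
\begin{equation}\label{reduce}
\|P_2UP_1\|\leq1-4p^2+4p^2\|MUM\| .
\end{equation}

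Let $l$ be an integer with $l\delta>2$, and let $K$ be an interval of length $2$. The four sets $K-il(y'-y)$, $0\leq i\leq3$, are disjoint. So for each $g\in\ell^2(\Rh)$ there is $i\leq3$ such that $\|\one_K\tau^{il}g\|\leq\|g\|/2$. By the triangle inequality,
\begin{equation}\label{escape}
\|\one_Kg\|\leq\tfrac12\|g\|+3l\,\|g-\tau g\| .
\end{equation}

Now take a unit vector $u$, and put $g=Mu$ and $h=Ug$. By \eqref{ping},
$$\|g\|^2\leq\|\one_Ig\|^2+\|\one_{I'}h\|^2 .$$
One of the two norms on the right is thus at least $\|g\|/\sqrt2$. As $\|h\|=\|g\|$ and $1/\sqrt2-1/2>1/5$, inequality \eqref{escape} gives
$$\max\big(\|g-\tau g\|,\|h-\tau h\|\big)\geq\frac{\|g\|}{15\,l}.$$
We apply the parallelogram law twice, and use $\|g-\tau g\|\leq\|u-\tau u\|$ and $\|Mh\|\leq\|g\|$, to obtain
$$\|Mh\|^2=1-\tfrac14\|u-\tau u\|^2-\tfrac14\|h-\tau h\|^2\leq1-\frac{\|g\|^2}{900\,l^2}\leq1-\frac{\|Mh\|^2}{900\,l^2}.$$
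Since $Mh=MUMu$, this shows that $\|MUM\|^2\leq(1+1/(900\,l^2))^{-1}$. By \eqref{reduce}, $\|P_2UP_1\|$ is bounded by a number less than $1$ that depends only on $p$ and $\delta$.
\end{proof}

\begin{proof}[Proof of ii)]
By the Cauchy-Schwarz inequality,
$$\|\one_IP_1g\|^2\leq\sum_{x\in I}\sum_{y\in\RR}\PP(V_1(\lambda)=y)\,|g(x-y)|^2=\sum_{x\in\RR}|g(x)|^2\,\PP(x+V_1(\lambda)\in I).$$
So $\|\one_IP_1\|\leq\sqrt{Q_1(R)}$. The same bound for the adjoint of $P_2$ gives $\|P_2\one_{I'}\|\leq\sqrt{Q_2(R)}$. By \eqref{ping},
$$P_2UP_1=P_2U\one_IP_1+P_2\one_{I'}U\one_{\Rh\setminus I}P_1,$$
and hence $\|P_2UP_1\|\leq\sqrt{Q_1(R)}+\sqrt{Q_2(R)}$.
\end{proof}

\section{Proof of Lemma \ref{Lconc}}\label{Aconc}

We first recall a classical concentration bound. Let $V$ be the sum of the points of a Poisson process on $\Rh$ with finite intensity measure $\Pi$, and put
$$K:=\int(1\wedge y^2)\,\Pi(dy),$$
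where the integrand equals $1$ at $y=\infty$. If $K>0$, then for a universal constant $C$,
\begin{equation}\label{esseen}
\sup_{x\in\RR}\PP(V\in[x,x+2])\leq CK^{-1/2}.
\end{equation}
To see this, suppose first that $\Pi(\{\infty\})=0$. By Esseen's inequality \cite{Ess}, the left side is at most a constant times
$$\int_{-1}^1|\EE(e^{i\omega V})|\,d\omega=\int_{-1}^1\exp\Big(-\int(1-\cos\omega y)\,\Pi(dy)\Big)d\omega .$$
Jensen's inequality for the probability measure $K^{-1}(1\wedge y^2)\Pi(dy)$ bounds this by
$$\sup_{y\neq0}\int_{-1}^1\exp\Big(-K\,\frac{1-\cos\omega y}{1\wedge y^2}\Big)d\omega=O(K^{-1/2}).$$
In general, $V$ is finite with probability $e^{-\Pi(\{\infty\})}$. If $\Pi(\{\infty\})\geq K/2$, this already gives \eqref{esseen}. Otherwise we apply the previous bound to the sum of the finite points.

By \eqref{intensity}, $V_j(\lambda)$ is a sum of this type, with
$$K=K_j(\lambda):=W_j\int_0^{s_j}e^{\beta(s_j-s)}\,\EE\big(1\wedge G_{Y(s)}(\lambda)^2\big)\,ds .$$
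So it is enough to prove that $K_j(\lambda)\to\infty$ uniformly in $|\lambda|\leq R$.

Suppose that $\beta>0$. With probability $e^{-s}$ the tree $Y(s)$ is a single vertex, and then $G_{Y(s)}(\lambda)=1/\lambda$. Hence
$$K_j(\lambda)\geq(1\wedge R^{-2})\,W_je^{\beta s_j}\int_0^{s_j}e^{-(1+\beta)s}ds,$$
which tends to infinity by \eqref{env}.

Suppose now that $\beta=0$, and that $K_j(\lambda)\leq D$ for some $D\geq1$ and some $|\lambda|\leq R$. Let $s\leq s_j$. By \eqref{schur}, $G_{Y(s)}(\lambda)=1/(\lambda-V)$, where $V$ is a Poisson sum with intensity
$$\Pi_s=\int_0^s\PP(G_{Y(r)}(\lambda)\in\cdot\,)\,dr.$$
This measure has mass $s$, and $\int(1\wedge y^2)\Pi_s(dy)\leq D$. With probability at least $e^{-D}$, there is no point outside $[-1,1]$. The sum of the points in $[-1,1]$ is independent of this event. Its variance is at most $D$, and by the Cauchy-Schwarz inequality the square of its mean is at most $sD$. Markov's inequality then gives
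$$\PP\big(V^2\leq2D(1+s)\big)\geq\tfrac12e^{-D}.$$
On this event $(\lambda-V)^2\leq2R^2+4D(1+s)$. Therefore
$$D\geq K_j(\lambda)\geq\frac{e^{-D}}2\int_0^{s_j}\frac{ds}{2R^2+4D(1+s)} .$$
The right side does not depend on $\lambda$ and tends to infinity with $j$. So for each $D$, we have $\inf_{|\lambda|\leq R}K_j(\lambda)\geq D$ for all large $j$. \qed

\end{document}
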